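\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}

\newcommand{\br}{\mathbb{R}}
\newcommand{\bz}{\mathbb{Z}}
\newcommand{\bp}{\mathbb{P}}
\newcommand{\be}{\mathbb{E}}
\newcommand{\ca}{\mathcal{A}}
\newcommand{\ce}{\mathcal{E}}
\newcommand{\cf}{\mathcal{F}}
\newcommand{\cg}{\mathcal{G}}
\newcommand{\cp}{\mathcal{P}}
\newcommand{\mx}{\mathsf{M}}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\norm}[1]{\lVert #1\rVert}
\DeclareMathOperator{\vol}{vol}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[The sharp $A_2$ exponent in any number of parameters]{The sharp $A_2$ exponent for singular integrals in any number of parameters}
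\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every paraproduct free $d$-parameter singular integral has norm at most $C_\varepsilon[w]_{A_2}^{3/2-1/(2d)+\varepsilon}$ on $L^2(w)$. For every $d$, the exponent $3/2-1/(2d)$ is optimal, already for the $d$-fold Hilbert transform.

The main point is that Haar coefficients can be traded for Carleson coefficients over rectangles without losing a power of $[w]_{A_2}$. The rectangles through a typical point are then counted by means of a covering theorem of I. B\'ar\'any and J. Lehel.
\end{abstract}
\maketitle

\section{}
Multi-parameter weights and singular integrals are defined in terms of rectangles $R=R_1\times\dots\times R_d$, where each $R_i$ is a cube in $\br^{m_i}$. The number $d\geq2$ of parameters is arbitrary, and $\av{f}_R$ denotes the average of $f$ over $R$.

\begin{definition}[Muckenhoupt characteristic over rectangles]
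For a weight $w$, we set $[w]_{A_2}:=\sup_R\av{w}_R\av{w^{-1}}_R$.
\end{definition}

\begin{definition}[Paraproduct free singular integrals]
A {\it cancellative shift} of complexity $k$ is a sum $\sum_KS_K$ over the rectangles of a product of dyadic systems. The kernel of $S_K$ is supported on $K\times K$ and bounded by $1/|K|$. In each of its $2d$ variables, it has mean zero and is constant on the $k$th generation subcubes of the corresponding side of $K$.

A singular integral $T$ is {\it paraproduct free} if, for some $\delta>0$ and some random cancellative shifts $S^k$ of complexity $k$, we have
\begin{equation}\label{representation}
\av{Tf,g}=C_T\sum_{k\geq1}2^{-\delta k}\,\be\av{S^kf,g}
\end{equation}
for all test functions $f$ and $g$.
\end{definition}

\begin{remark}
(a) By the representation theorems of H. Martikainen \cite{martikainen} for $d=2$ and Y. Ou \cite{ou} for all $d$, a multi-parameter Calder\'on--Zygmund operator has the form \eqref{representation} up to paraproduct terms. This explains the name.

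(b) Examples are the Haar multipliers over rectangles, the tensor products of Riesz transforms, and the $d$-fold Hilbert transform $H_1\cdots H_d$ on $\br^d$.
\end{remark}

In one parameter, the norm on $L^2(w)$ grows linearly in $[w]_{A_2}$. This was shown by S. Petermichl \cite{petermichl} for the Hilbert transform and by T. Hyt\"onen \cite{hytonen} for all Calder\'on--Zygmund operators. For $H_1\cdots H_d$, one-variable examples and iteration place the optimal exponent between $1$ and $d$.

The problem of sharp weighted bounds in two parameters is raised in \cite{martikainen}. A. Barron and J. Pipher \cite{barron} obtained quantitative bounds from sparse forms that involve square functions. Their question on sparse and Carleson collections of rectangles was answered by T. S. H\"anninen \cite{hanninen}. However, the usual sparse domination fails for rectangles, as shown by A. Barron, J. M. Conde-Alonso, Y. Ou and G. Rey \cite{bcor} and, for $H_1H_2$, by B. Hu \cite{hu}. For the strong maximal function, A. K. Lerner \cite{lerner} disproved the linear bound, and S. Ombrosi and G. Rey \cite{ombrosi} improved on the exponent given by iteration.

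We determine the optimal exponent for singular integrals in every number of parameters:

\begin{theorem}[The $A_2$ exponent in $d$ parameters]\label{main}
Let $\alpha_d:=\frac32-\frac1{2d}$.
\begin{enumerate}[label=(\alph*)]
\item For every paraproduct free $d$-parameter singular integral $T$ and every $\varepsilon>0$, we have
$$
\norm{T}_{L^2(w)\to L^2(w)}\leq C_{T,\varepsilon}[w]_{A_2}^{\alpha_d+\varepsilon}.
$$
\item There are weights $w$ on $\br^d$ with arbitrarily large $[w]_{A_2}$ such that
$$
\norm{H_1\cdots H_d}_{L^2(w)\to L^2(w)}\geq c_d[w]_{A_2}^{\alpha_d}.
$$
\end{enumerate}
\end{theorem}

\begin{remark}
We do not know whether $\varepsilon$ can be removed, and we do not treat operators with paraproduct terms.
\end{remark}

The main contribution is part (a). The proof is organized as follows:
\begin{itemize}
\item First and second steps: We pass to a finite dyadic model and dominate sums of squared Haar coefficients by Carleson sums.
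\item Third and fourth steps: On the rectangles through a typical point, the logarithm of the average of a weight is nearly monotone and nearly supermodular. This allows us to count such rectangles.
\item Fifth and sixth steps: We divide the coordinate directions, and the characteristic, between $w$ and $w^{-1}$. This gives part (a).
\item Seventh step: We construct the weights of part (b).
\end{itemize}

\subsection*{First step: A finite model and crude estimates}
Until the seventh step, an interval is a dyadic subinterval of $[0,1)$ of length at least $2^{-N}$, and a rectangle is a product of $d$ intervals. No constant depends on $N$. Functions are constant on minimal rectangles, and we identify a point with the minimal rectangle containing it.

For $U\subseteq[d]:=\{1,\dots,d\}$, we write $R_U:=\prod_{i\in U}R_i$ and $U^c:=[d]\setminus U$, and we abbreviate $\{i\}^c$ to $i^c$. Let $\Delta_Uf(R)$ be the average over $R$ of $f\prod_{i\in U}r_i$, where $r_i$ equals $1$ and $-1$ on the two halves of $R_i$, and $r_i:=0$ if $R_i$ is minimal. We write $\Delta:=\Delta_{[d]}$. For a weight $v$ and a collection $\ca$ of rectangles, we set
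$$
\ell(R):=\log\av{v}_R,\qquad \gamma_R(v):=\exp\av{\log v}_R,\qquad \ce_v(f;\ca):=\sum_{R\in\ca}\frac{|\Delta f(R)|^2}{\av{v}_R}|R|.
$$
We call $\ell(R)$ the {\it level} of $R$.

Fix $\varepsilon>0$, an integer $k\geq0$, a power of two $Q$, and weights $\sigma,w$ such that
\begin{equation}\label{pair}
1\leq\av{\sigma}_R\av{w}_R\leq Q\quad\text{for all }R.
\end{equation}
Let $q:=\max\{2^kQ,q_0\}$, with $q_0=q_0(d,\varepsilon)$ sufficiently large. We write $R\prec K$ if $R\subseteq K$ and $|R|\geq2^{-k}|K|$.

\begin{proposition}[The upper bound in the finite model]\label{model}
We have
\begin{equation}\label{form}
\sum_K\sum_{R,R'\prec K}\frac{|R||R'|}{|K|}|\Delta f(R)||\Delta g(R')|\leq C_{d,\varepsilon}\,q^{2\varepsilon}Q^{\alpha_d}\norm{f}_{L^2(1/\sigma)}\norm{g}_{L^2(1/w)}.
\end{equation}
\end{proposition}

This implies Theorem \ref{main}(a). Indeed, consider finitely many terms of a shift of complexity $k'$. Bisect the cubes one coordinate at a time, and replace $w^{-1}$, $w$, $f$ and $g$ by their conditional expectations on a fine generation. The first two then satisfy \eqref{pair}, and the norms of $f$ and $g$ do not increase. On each product of maximal cubes, the form of the shift is bounded by the left-hand side of \eqref{form} with $k=k'\sum_im_i$. For small $\varepsilon$, the resulting estimates can be summed in \eqref{representation}.

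In the proof of Proposition \ref{model}, the letters $M$ and $M'$ denote fixed exponents, eventually determined by $d$ and $\varepsilon$. Constants $C_d$ depend only on $d$, whereas constants $C$ may depend also on the fixed exponents. The notation $A\lessapprox B$ means $A\leq C(\log q)^CB$.

A weight in at most $d$ variables is {\it admissible} if its dyadic characteristic is at most $q$. The weights $\sigma$ and $w$ have characteristic at most $Q$. Fixing or averaging some of the variables does not increase the characteristic. Let $\mx$ be the dyadic strong maximal operator. We use the following standard facts, where $v$ is admissible.
\begin{enumerate}[label=(F\arabic*)]
\item\label{f1} By Chebyshev's inequality, $|\log v-\ell(R)|\leq t$ outside a fraction $2qe^{-t}$ of $R$. Also, $\av{v}_R\leq[v]_{A_2}\gamma_R(v)$.
\item\label{f2} In one variable, $v(E)/v(I)\leq2(|E|/|I|)^{c/q}$ for $E\subseteq I$; see \cite{hp}.
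\item\label{f3} For $2\leq p<\infty$, the operator $\mx$, its $\ell^2$-valued extension, and the dyadic square function in one variable have norms at most $C_dp^d$ on $L^p$ and at most $q^{C(d,p)}$ on $L^p(v)$. This follows from the one-variable estimates; see \cite{cmp}.
\item\label{f4} A dyadic martingale whose square function is at most $s$ deviates from its initial value by $t$ with probability at most $2e^{-t^2/(2s^2)}$; see \cite{cww}.
\end{enumerate}

We call non-negative coefficients $\pi=\{\pi_R\}$ {\it Carleson} if $\sum_{R\subseteq\Omega}\pi_R|R|\lessapprox|\Omega|$ for all sets $\Omega$. By the dual formulation \cite[Proposition 1.4]{hanninen}, this is equivalent to
\begin{equation}\label{dual}
\sum_R\pi_R|R|a_R\lessapprox\int\sup_Ra_R1_R\quad\text{for all }a_R\geq0.
\end{equation}

\begin{lemma}[Crude estimates for rectangles]\label{crude}
Let $v$ be admissible, let $\Omega$ be the union of a collection $\ca$, let $\pi$ be Carleson, and fix $M$.
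\begin{enumerate}[label=(\alph*)]
\item If $|E\cap R|\geq\delta|R|$ for all $R\in\ca$, or if $v(E\cap R)\geq\delta v(R)$ for all $R\in\ca$, then $v(\Omega)\leq q^{C_d}\delta^{-2}v(E)$.
\item If $\av{v}_R\leq t$ for all $R\in\ca$, then $v(\Omega)\leq q^{C_d}t|\Omega|$.
\item If $\av{v}_R\leq B\gamma_R(v)$ for all $R\in\ca$, then $\sum_{R\in\ca}\pi_Rv(R)\lessapprox Bv(\Omega)$.
\item Let $h:=(M+C_d)\log q$. There is a set $X$ with $v(X)\leq q^{-M}v(\Omega)$ such that $\ell(P)\geq\ell(R)-h$ whenever $P\subseteq R\subseteq\Omega$ and $P\not\subseteq X$.
\item Let $t\leq C\log q$. There is a set $X$ with $v(X)\leq q^{-M}v(\Omega)$ such that, for all $P\not\subseteq X$,
$$
\sum\{\pi_R:\ P\subseteq R\subseteq\Omega,\ |\ell(R)-\ell(P)|\leq t\}\lessapprox1.
$$
\end{enumerate}
\end{lemma}

\begin{proof}
The first half of (a) follows from \ref{f3}. Let $u:=\sup_{R\in\ca}\av{v}_R1_R$. The set $\{v\leq2u\}$ fills half of each $R\in\ca$, and hence $v(\Omega)\leq q^{C_d}\int u$. This proves (b). Under the second hypothesis of (a), Jensen's inequality gives $\delta^2\av{v}_R\leq\av{v^{-1/2}\mx(v1_E)}_R^2$. Therefore $\delta^2\int u\leq q^{C_d}v(E)$ by \ref{f3}, which completes (a).

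Since $\gamma_R(v)\leq\av{v^{1/2}}_R^2$, part (c) follows from \eqref{dual} and the maximal theorem. In the same way, $u^*:=\sup_{R\subseteq\Omega}\av{v}_R1_R$ satisfies $\int u^*\leq C_dq\,v(\Omega)$.

If $P\subseteq R\subseteq\Omega$ and $\ell(P)<\ell(R)-h$, then half of $P$ lies in $\{v\leq2e^{-h}u^*\}$. This set has $v$-measure at most $C_dqe^{-h}v(\Omega)$, and (d) follows from (a).

For (e), let $g_n:=\sum\pi_R1_R$, where the sum is over the $R\subseteq\Omega$ with $|\ell(R)-n|\leq t+1$, and let $O_n$ be the union of these $R$. By \eqref{dual} and duality, $\norm{g_n}_p\lessapprox p^d|O_n|^{1/p}$. Taking $p=M'\log q$, we see that $g_n\lessapprox1$ outside a set of measure $q^{-M'}|O_n|$. Apply (b) to the rectangles $P$ in this set with $|\ell(P)-n|\leq1$. Then sum over $n\in\bz$, using $\sum_ne^n1_{O_n}\leq Ce^tu^*$, and take $M'$ large.
\end{proof}

\begin{lemma}[Bessel inequalities in one variable]\label{bessel}
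In one variable, we have $\ce_\rho(g;\ca)\leq C_1D\int|g|^2/\rho$, with an absolute constant $C_1$, in both of these cases:
\begin{enumerate}[label=(\alph*)]
\item $\rho$ is any weight, $D\geq1$, and $\lambda\leq\av{\rho}_J\leq e^D\lambda$ for all $J\in\ca$.
\item $v\leq\rho\leq tv$ for an admissible $v$, and $D=q\log(2t)$.
\end{enumerate}
\end{lemma}

\begin{proof}
This is the usual argument with weighted Haar functions. Write $g=\phi\rho$, and let $\phi_J$ be the $\rho$-average of $\phi$ over $J$. The difference $\Delta g(J)-\phi_J\Delta\rho(J)$ is bounded by $\av{|d_J|\rho}_J$, where $d_J$ is the $\rho$-martingale difference of $\phi$. These terms are handled by orthogonality. By the dyadic Carleson embedding theorem, it remains to prove that $\ce_\rho(\rho;\{J\in\ca:J\subseteq I\})\leq CD\rho(I)$.

If $\Phi$ is convex and $\Phi''(s)\geq1/s$ on $[\av{\rho}_J,2\av{\rho}_J]$, then the mean of $\Phi(\av{\rho})$ over the two children of $J$ exceeds $\Phi(\av{\rho}_J)$ by at least $|\Delta\rho(J)|^2/(8\av{\rho}_J)$. We sum these increments. In case (a), take $\Phi''(s)=s^{-1}1_{[\lambda,2e^D\lambda]}(s)$ with $0\leq\Phi(s)\leq(D+1)s$. In case (b), take $\Phi(s)=s\log(s/\av{\rho}_I)$, and note that $\rho(I\cap\{\rho>e^s\av{\rho}_I\})\leq2te^{-cs/q}\rho(I)$ by \ref{f2}.
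\end{proof}

Let $v$ be admissible, $|f|\leq v1_F$ and $0<\tau\leq1$. Applying case (b) in each variable to $\rho=v(1+\tau^{-1}1_F)$, we obtain
\begin{equation}\label{tail}
\ce_v\big(f;\{R:v(F\cap R)\leq\tau v(R)\}\big)\leq q^{C_d}\tau^{1/2}v(F).
\end{equation}
For $\tau=1$, this is a crude bound for the sum over all rectangles.

\begin{lemma}[Restricted type suffices]\label{restricted}
Let $v$ be admissible and $B\geq1$. If $\ce_v(f;\ca)\leq Bv(F)$ whenever $|f|\leq v1_F$, then $\ce_v(f;\ca)\lessapprox B\int|f|^2/v$ for all $f$.
\end{lemma}

\begin{proof}
Order the points by decreasing $|f|/v$. Let $F_j$ consist of the points at which the cumulative $v$-mass lies in $(2^{j-1},2^j]$. Then $f=\sum_jc_jf_j$ with $|f_j|\leq v1_{F_j}$, $v(F_j)\leq2^j$ and $\sum_jc_j^22^j\leq4\int|f|^2/v$.

Let $i\leq j$ and $\tau:=2^{-(j-i)/4}$. Let $\Omega$ be the union of the rectangles with $v(F_i\cap R)>\tau v(R)$, so that $v(\Omega)\leq q^{C_d}\tau^{-2}2^i$. On these rectangles, we may replace $f_j$ by $f_j1_\Omega$. On the others, we apply \eqref{tail} to $f_i$. Together with the Cauchy--Schwarz inequality and the hypothesis, this gives
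$$
\sum_{R\in\ca}\frac{|\Delta f_i(R)||\Delta f_j(R)|}{\av{v}_R}|R|\leq\min\{B,q^{C_d}2^{-(j-i)/16}\}\,2^{(i+j)/2}.
$$
Schur's test completes the proof.
\end{proof}

\subsection*{Second step: From Haar coefficients to Carleson coefficients}
We build Carleson coefficients from the square functions of level sets of the weight. Fix an admissible $v$, a set $\Omega$, and a number $h$ with $4\log q\leq h\leq C\log q$. Let $\kappa:=2d+4$. The following objects depend on an integer $n$.

Let $\Omega_n$ be the union of the rectangles $R\subseteq\Omega$ with $|\ell(R)-nh|\leq h$. For $0\leq i\leq d$, a rectangle $P\subseteq\Omega_n$ is of {\it stage $i$} if $|\ell(P)-nh|\leq(i\kappa+1)h$. For $i\in[d]$, let $\eta_i$ be the indicator of $\Omega\cap\{|\log v-nh|\leq i\kappa h\}$. By \ref{f1}, for $P\subseteq\Omega_n$,
\begin{equation}\label{stage}
\begin{aligned}
|\ell(P)-nh|\leq(i\kappa-1)h\ &\Longrightarrow\ \av{\eta_i}_P\geq\tfrac78,\\
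\av{\eta_i}_P\geq\tfrac12\ &\Longrightarrow\ P\text{ is of stage }i.
\end{aligned}
\end{equation}
We set $a_i(P):=1$ if $P_i$ is minimal, and otherwise
$$
a_i(P):=(\log q)^2\max\{|\Delta_{\{i\}}\eta_i(P')|^2:\ P'\supseteq P,\ P'_i=P_i\}.
$$
Shrinking the sides other than $P_i$ does not decrease $a_i(P)$. We define
$$
\pi^{n,i}_P:=\prod_{j\leq i}a_j(P),\qquad G_i(z):=\sum_{I\ni z_i}a_i(I\times z_{i^c})\geq1,\qquad G^n:=\prod_{i=1}^dG_i.
$$
For any collection of rectangles $P\ni z$ with distinct $(P_1,\dots,P_i)$, we have
\begin{equation}\label{overlap}
\sum_P\pi^{n,i}_P\leq G^n(z).
\end{equation}

We also need random stopping intervals. Fix $i$ and the sides $P_{i^c}$, and identify an interval $J$ with the rectangle $J\times P_{i^c}$. Let $t$ be uniformly distributed in $[0,1)$, and let $s(J):=\sum_{J'\supseteq J}a_i(J')$. We call $J$ {\it stopping} if $(s(J)-a_i(J),s(J)]$ meets $t+\bz$. This has probability at most $a_i(J)$, and minimal intervals are always stopping. The {\it successors} of a non-minimal $J$ are the maximal stopping intervals strictly inside $J$. They partition $J$.

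\begin{lemma}[Properties of the construction]\label{construction}
Fix $M$.
\begin{enumerate}[label=(\alph*)]
\item We have $\sum_n\int_{\Omega_n}G^nv\leq q^{C_d}v(\Omega)$.
\item The sum of $\pi^{n,d}_P$ over those $n$ for which $P$ is of stage $d$ can be written as $\pi_P+\pi'_P$. Here $\pi$ is Carleson, $\pi'\geq0$ and $\sum_P\pi'_Pv(P)\leq q^{-M}v(\Omega)$.
\item If $P$ is of stage $i-1$, then its successors in direction $i$ that are not of stage $i$ have total $v$-measure at most $q^{-M}v(P)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $E_n:=\{\eta_d=1\}$. These sets have bounded overlap. By \eqref{stage}, we have $|\Omega_n|\leq C_d|E_n|$ and $v(\Omega_n)\leq q^{C_d}v(E_n)$. The function $(G_i-1)^{1/2}/\log q$ is the $\ell^2$-norm of the maximal functions, in the other variables, of the martingale differences of $\eta_i$ in the $i$th variable. Thus (a) follows from \ref{f3} with $p=2d$ and H\"older's inequality.

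By the unweighted part of \ref{f3} with $p=C\log q$, we have $G^n\lessapprox1$ outside a set $H_n$ with $|H_n|\leq q^{-M'}|E_n|$. We assign the term $\pi_P^{n,d}$ to $\pi_P$ if $|P\cap H_n|\leq|P|/4$, and to $\pi'_P$ otherwise.

In the first case, half of $P$ lies in $\{|\log v-nh|\leq(d\kappa+2)h\}\setminus H_n$. These sets have bounded overlap in $n$, so $\pi$ is Carleson by \eqref{overlap}. In the second case, $P\subseteq\{\mx1_{H_n}>1/4\}\cap\Omega_n$. By \eqref{overlap} and the Cauchy--Schwarz inequality, these terms satisfy $\sum_P\pi_P^{n,d}|P|\lessapprox q^{-M'/2}|E_n|$. Moreover, $\av{v}_P|E_n|\leq q^Cv(E_n)$, with $C$ independent of $M'$. This proves (b).

For (c), both halves of $P$ in direction $i$ have $\av{\eta_i}\geq3/4$. The sum of $a_i$ over the intervals strictly between $P_i$ and a successor is less than $1$. Consider the first intervals on the way to the successors at which $\av{\eta_i}<1/2$. By \ref{f4}, they cover a fraction at most $2\exp(-(\log q)^2/32)$ of $P$. Their parents are of stage $i$, so $v$ has average at most $q^C\av{v}_P$ on each of them. They contain all the successors that are not of stage $i$, and (c) follows since $q\geq q_0$.
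\end{proof}

\begin{proposition}[Domination by a Carleson sum]\label{domination}
Given an admissible $v$, a set $\Omega$ and an exponent $M$, there are Carleson coefficients $\pi$ on the rectangles in $\Omega$ with the following property.

Let $\ca$ be a collection of rectangles in $\Omega$. For each $R\in\ca$, let $X_R$ be a set with $v(X_R\cap R)\leq q^{-(d+1)M}v(R)$. Let $\cg$ consist of the rectangles $P$ such that, for some $R\in\ca$,
$$
P\subseteq R,\qquad|\ell(P)-\ell(R)|\leq C_d\log q,\qquad v(X_R\cap P)\leq q^{-M}v(P).
$$
Then, whenever $|f|\leq v1_F$,
$$
\ce_v(f;\ca)\lessapprox\sum_{P\in\cg}\pi_Pv(F\cap P)+q^{C_d-M}v(\Omega).
$$
\end{proposition}

\begin{proof}
Take $h=4\log q$, and take $\pi$ from Lemma \ref{construction}. Fix $n$. Let $\cg_0$ consist of the members of $\ca$ of stage $0$. For $i\geq1$, let $\cg_i$ consist of the rectangles $P$ of stage $i$ such that $P\subseteq R$ and $v(X_R\cap P)\leq q^{-(d+1-i)M}v(P)$ for some $R\in\cg_0$. Put $\theta_i(P):=1$ for $P\in\cg_i$ and $\theta_i(P):=q^{2i-M}$ otherwise, and define
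$$
\Sigma_i:=\sum_{P\subseteq\Omega_n}\theta_i(P)\,\pi^{n,i}_P\,\frac{|\Delta_{\{i+1,\dots,d\}}f(P)|^2}{\av{v}_P}|P|.
$$
We claim that $\Sigma_{i-1}\lessapprox\Sigma_i$.

Fix $P_{i^c}$, and work in the $i$th variable. Let $u$ be the average of $v$ over $P_{i^c}$, and let $g$ be the function with $\av{g}_J=\Delta_{\{i+1,\dots,d\}}f(J\times P_{i^c})$. The factor $\pi_P^{n,i-1}1_{P\subseteq\Omega_n}$ does not decrease when $P_i$ shrinks. Integrating over its level sets, we see that it suffices to prove
\begin{equation}\label{onestep}
\sum_{J\subseteq I}\theta_{i-1}(J)\frac{|\Delta g(J)|^2}{\av{u}_J}|J|\lessapprox\sum_{J\subseteq I}\theta_i(J)a_i(J)\frac{|\av{g}_J|^2}{\av{u}_J}|J|
\end{equation}
for every interval $I$.

Let $J^*$ be non-minimal, and either equal to $I$ or a stopping interval inside $I$. Its corona consists of the intervals in $J^*$ that lie in none of its successors. On the corona, $\Delta g$ is unchanged if we replace $g$ by
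$$
\tilde g:=\sum_{J\text{ successor of }J^*}\frac{\av{g}_J}{\av{u}_J}\,u1_J.
$$
Let $E$ be the union of the successors that are not in $\cg_i$, and let $\rho:=u(1+q^M1_E)$. If $J\in\cg_{i-1}$ is in the corona, then $u(E\cap J)\leq2q^{-M}u(J)$, by Lemma \ref{construction}(c) and Markov's inequality. Hence $\av{u}_J\leq\av{\rho}_J\leq3\av{u}_J$.

We apply Lemma \ref{bessel}(a) with the weight $\rho$ to these intervals, and Lemma \ref{bessel}(b) with the weight $u$ to the rest of the corona. The contribution of the corona to the left-hand side of \eqref{onestep} is therefore
$$
\lessapprox\sum_{J\text{ successor of }J^*}\theta_i(J)\frac{|\av{g}_J|^2}{\av{u}_J}|J|.
$$
Each stopping interval is a successor of at most one $J^*$. Summing over $J^*$ and averaging over $t$ proves \eqref{onestep}, and hence the claim.

Finally, $\ce_v(f;\cg_0)\leq\Sigma_0$ and $|\av{f}_P|^2|P|/\av{v}_P\leq v(F\cap P)$. We sum over $n$. Lemma \ref{construction}(b) handles the terms of $\Sigma_d$ with $P\in\cg_d\subseteq\cg$, and Lemma \ref{construction}(a) handles the others.
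\end{proof}

\subsection*{Third step: The level function at a typical point}
The difficulty in the next statement is that a single exceptional set must serve all the rectangles through a point, however many there are.

\begin{proposition}[Monotonicity, supermodularity and covering]\label{geometry}
Given $M$, there is $h=C\log q$ with the following property. Let $v$ be an admissible weight in at most $d$ variables, and let $K$ be a rectangle. Then there are Carleson coefficients $\pi$ on the subrectangles of $K$ and a set $X$ with $v(X)\leq q^{-M}v(K)$ such that, whenever $z\notin X$ and $z\in P\subseteq R\subseteq K$:
\begin{enumerate}[label=(\roman*)]
\item\label{mono} $\ell(P)\geq\ell(R)-h$.
\item\label{super} $\ell(P_U\times R_{U^c})+\ell(R_U\times P_{U^c})\leq\ell(P)+\ell(R)+h$ for every $U$.
\item\label{cover} $\sum\{\pi_{P'}:\ z\in P'\subseteq R,\ \ell(P')\leq\ell(R)+h\}\geq1$.
\item\label{count} $\nu(z):=\sum_{P'\ni z}\pi_{P'}\leq q^C$.
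\end{enumerate}
\end{proposition}

\begin{proof}
We remove finitely many sets, each of relative $v$-measure at most $q^{-M-1}$, and we increase $h$ as needed. Part \ref{mono} is Lemma \ref{crude}(d). By \ref{f2}, applied in one variable at a time, we may assume that $\ell(z)\leq\ell(K)+q^2$. Then all the levels at $z$ lie within $2q^2$ of $\ell(K)$. Part \ref{count} follows from Lemma \ref{crude}(c) and Markov's inequality, once $\pi$ is chosen.

{\it Proof of \ref{super}.} First, consider two variables, with $z=(x,y)$, $R=I\times J$ and $P=I'\times y$. Let $h_0$ be the constant in \ref{mono}, and let $t:=\lfloor\ell(I\times y)\rfloor$ and $s:=\lceil\ell(R)+h_0\rceil$. Let $I^*\supseteq I$ be the largest interval in $K_1$ with $\ell(I^*\times y)\geq t$. Let $J^*\ni y$ be the smallest interval with $\ell(I^*\times J^*)\leq s$. By \ref{mono}, we have $J^*\subseteq J$.

For fixed $y$, $t$ and $s$, the possible intervals $I^*$ are disjoint, and each determines $J^*$. The ratio $\av{v}_{I'\times J^*}/\av{v}_{I'\times y}$, for $I'\subseteq I^*$, is a positive martingale for the measure $v(\cdot,y)$. Its initial value is at most $e^{s-t}$. By Doob's inequality, it stays below $q^{M'}e^{s-t}$ outside a set of relative measure $q^{-M'}$. There are at most $q^5$ pairs $(t,s)$, so we can remove all these sets. Then
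$$
\ell(I'\times J)\leq\ell(I'\times J^*)+h_0\leq\ell(I'\times y)+s-t+M'\log q+h_0,
$$
which is \ref{super} in this special case.

In general, by telescoping, it suffices to treat $P$ and $R$ that differ only in two sides $i$ and $j$. Take $z'\in P$. In the four rectangles of \ref{super}, replace $P_j$ and all the sides outside $\{i,j\}$ by the coordinates of $z'$. By \ref{f1}, for half of the points $z'\in P$ this changes each of the four levels by at most $\log(16q)$. Thus, if \ref{super} fails, then the special case fails at half of the points of $P$, on their coordinate planes, with the constant $h-4\log(16q)$. By the special case on each plane and Lemma \ref{crude}(a), the union of all such $P$ can be removed.

{\it Proof of \ref{cover}.} We use the construction of the second step with $\Omega=K$ and with an $h$ for which \ref{mono} and \ref{super} hold.

First, we cover a fixed rectangle $R$. Choose $n$ so that $R$ is of stage $0$. Split $R$ into successors in the directions $1,\dots,d$ in turn, with independent random choices, leaving minimal sides as they are. Averaging gives $1_R=\sum_Pp_P1_P$ with $0\leq p_P\leq\pi_P^{n,d}$. By Lemma \ref{construction}(c) and Markov's inequality, there is a set $B_R\subseteq R$ with $v(B_R)\leq q^{-M'}v(R)$ such that
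\begin{equation}\label{fixed}
\sum\{\pi^{n,d}_P:\ z\in P\subseteq R,\ P\text{ of stage }d\}\geq\tfrac12\quad\text{for }z\in R\setminus B_R.
\end{equation}

Next, we show that outside a removable set, for all $n$ and all $R\ni z$ of stage $0$,
\begin{equation}\label{weakcover}
\sum\{\pi^{n,d}_P:\ z\in P\subseteq R,\ P\text{ of stage }d\}\geq q^{-3d}.
\end{equation}
Fix a direction $i$ and integers $t_i,\dots,t_d$ with $|t_jh-\ell(K)|\leq q^3$. Let $J\subseteq K_i$ be the largest interval containing $z_i$ with $\ell(J\times z_{i^c})>t_ih$, and let $J:=z_i$ if there is none. For $j=i+1,\dots,d$ in turn, let $I_j\subseteq K_j$ be the smallest interval containing $z_j$, if there is one, such that
$$
\ell(z_1\times\dots\times z_{i-1}\times J\times I_{i+1}\times\dots\times I_j\times z_{j+1}\times\dots\times z_d)\leq t_jh.
$$
These intervals do not change when $z_i$ moves in $J$. We call a rectangle through $z$ {\it canonical} if its last sides are $J,I_{i+1},\dots,I_d$ for some choice of the integers.

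Every $P\ni z$ in $K$ contains a canonical rectangle with the same first $i-1$ sides, whose level differs from $\ell(P)$ by at most $(2d+2)h$. Indeed, take the least $t_i$ with $t_ih\geq\ell(P_i\times z_{i^c})+h$. Then $J\subseteq P_i$ by \ref{mono}, and $\ell(J\times z_{i^c})\leq t_ih+\log2$. By \ref{super}, replacing $P_i$ by $J$ raises the level of $P$ by at most $4h$. Then take each $t_j$ to be the least integer for which $P_j$ satisfies the condition that defines $I_j$. We get $I_j\subseteq P_j$, and by \ref{super} each replacement raises the level by at most $2h$. The level cannot drop by more than $h$, by \ref{mono}.

Consider a canonical rectangle $P\subseteq\Omega_n$ with $\av{\eta_i}_P\geq7/8$, and shrink its $i$th side step by step towards $z_i$. We call $P$ {\it bad} if $\av{\eta_i}$ falls below $1/2$ while the sum of $a_i$ over the preceding rectangles is less than $q^{-2}$. For fixed $z_{i^c}$ and $P$, facts \ref{f4} and \ref{f2} show that such $z_i$ form a subset of $J$ of relative $v(\cdot,z_{i^c})$-measure at most $Ce^{-cq}$.

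Sum the coefficients $\pi_P^{n,i-1}$ of the bad rectangles at $z$, over all $n$, $i$ and $t_i,\dots,t_d$. By \eqref{overlap} and Lemma \ref{construction}(a), this sum has $v$-integral at most $q^{C_d}e^{-cq}v(K)$. We may therefore assume that it is at most $q^{-3d}$.

We now find by induction rectangles $P$ of stage $i$, with $z\in P\subseteq R$ and with distinct $(P_1,\dots,P_i)$, such that $\sum_P\pi_P^{n,i}\geq q^{-3i}$. For $i=0$, take $R$. Given the rectangles for $i-1$, replace them by canonical ones. Their coefficients do not decrease, and they satisfy $\av{\eta_i}\geq7/8$ by \eqref{stage}. Discard the bad ones. Shrinking the $i$th side of any remaining one yields rectangles of stage $i$ with $\sum a_i\geq q^{-2}$; recall that $a_i=1$ on a minimal side. Since $(q^{-3(i-1)}-q^{-3d})q^{-2}\geq q^{-3i}$, this proves \eqref{weakcover}.

Finally, by Lemma \ref{construction} and Markov's inequality, we may assume that
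$$
\sum_n\sum_{P\subseteq\Omega_n}\pi_P^{n,d}1_{B_P}(z)<q^{-3d}\quad\text{and}\quad\sum_{P\ni z}\pi'_P\leq\tfrac14.
$$
Then some $P$ in \eqref{weakcover} has $z\notin B_P$. Applying \eqref{fixed} to this $P$ gives \ref{cover} for the coefficients $4\pi$, with $2(d\kappa+2)h$ in place of $h$.
\end{proof}

\subsection*{Fourth step: Counting the rectangles through a point}
This step is deterministic. We fix a point $z$. All rectangles contain $z$, and each use of \ref{mono} or \ref{super} takes place inside a rectangle in which these properties hold.

\begin{definition}[Volumes of faces]
For a rectangle $O$ and $U\subseteq[d]$, the {\it face} $\cf_U(O)$ consists of the rectangles $P\subseteq O$ with $P_{U^c}=O_{U^c}$. We say that $P'$ {\it covers} $P$ if $P'\subseteq P$ and $\ell(P')\leq\ell(P)+3h$. Let $\nu_U(O)$ be the least total mass of a measure on $\cf_U(O)$ for which each $P\in\cf_U(O)$ is covered by mass at least $1$. We set
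$$
\vol_U(O):=\max\prod_j\nu_{U_j}(O),
$$
where the maximum is over the partitions $\{U_j\}$ of $U$, and $\vol_\emptyset(O):=1$.
\end{definition}

Suppose that $\pi$ is a measure on $\cf_U(O)$ that satisfies \ref{cover} for every $R\in\cf_U(O)$. Then
\begin{equation}\label{volume}
\vol_U(O)\leq\pi(\cf_U(O)).
\end{equation}
Indeed, by linear programming duality, $\cf_{U_j}(O)$ carries a measure of mass $\nu_{U_j}(O)$ such that each rectangle of this face covers mass at most $1$. Let $\mu$ be the product of these measures, viewed on $\cf_U(O)$. If $P'\subseteq P$ and $\ell(P')\leq\ell(P)+h$, then $P'_{U_j}\times O_{U_j^c}$ covers $P_{U_j}\times O_{U_j^c}$, by \ref{mono} and \ref{super}. For each $P'$, such $P$ therefore have $\mu$-mass at most $1$. Integrating \ref{cover} against $\mu$ gives \eqref{volume}.

Intersections of rectangles were used by Ombrosi and Rey \cite{ombrosi} in the plane, where the members of an antichain through a point are linearly ordered. Our substitute for this order is the following.

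\begin{proposition}[I. B\'ar\'any and J. Lehel \cite{barany}]\label{boxes}
Every finite set in $\br^d$ is covered by at most $C_d$ closed axis-parallel boxes, each of which has two points of the set as opposite corners.
\end{proposition}

We apply this to rectangles through $z$, identified with the generations of their sides.

\begin{proposition}[The counting estimate]\label{counting}
There is a constant $b=b(d)$ with the following property. Let $S\subseteq[d]$, $1\leq A,B\leq q^C$ and $H\geq h$. Let $\pi$ be a measure on a collection $\cp$ of rectangles. Suppose that each $P\in\cp$ lies in a rectangle $K(P)$ in which \ref{mono} and \ref{super} hold, and write $\tilde P:=P_S\times K(P)_{S^c}$. Assume that:
\begin{enumerate}[label=(\Alph*)]
\item\label{hA} $\vol_{[d]}(P)\leq B$ and $\vol_S(\tilde P)\leq A$ for all $P\in\cp$.
\item\label{hB} If $P,P'\in\cp$, $L\subseteq P\cap P'$ and $\ell(L)\leq\ell(P)+bh$, then
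$$
\ell(L)\leq\ell(L_S\times K(P')_{S^c})+H.
$$
\item\label{hC} $\pi\{P\in\cp:P\supseteq L,\ \ell(L)\leq\ell(P)+bH\}\lessapprox1$ for every rectangle $L$.
\end{enumerate}
Then $\pi(\cp)\lessapprox B^{1-1/d}A^{1/d}$.
\end{proposition}

\begin{proof}
By pigeonholing, we may assume that each $\nu_U(P)$, and each $\nu_U(\tilde P)$ with $U\subseteq S$, is constant on $\cp$ up to a factor $2$. Fix $P^0\in\cp$. For $W\subseteq[d]$, put $B_W:=\vol_W(P^0)$ and $A_W:=\vol_{W\cap S}(\tilde P^0)$. For disjoint $U$ and $V$,
\begin{equation}\label{supermult}
B_UB_V\leq B_{U\cup V},\qquad A_UA_V\leq A_{U\cup V}.
\end{equation}

Let $\cp'\subseteq\cp$ be non-empty, and let $L$ be the intersection of its members. We call $\cp'$ {\it $t$-flat in $Z\subseteq[d]$} if $\ell(L)\leq\ell(P_Z\times L_{Z^c})+t$ for all $P\in\cp'$. We make three observations.

(1) By \ref{mono} and \ref{super}, flatness passes to subcollections and to subsets of $Z$, with an increase of $O(h)$ in $t$.

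(2) By \ref{super}, the drop in level caused by enlarging two disjoint groups of sides is at most the sum of the two separate drops plus $h$. In particular, $t$-flatness in two disjoint sets implies $(2t+h)$-flatness in their union.

(3) Let $O\supseteq L$ be contained in one of the rectangles $K(P)$. Suppose that $P_U\subseteq O_U$ for all $P\in\cp'$ and that $\ell(L)\leq\ell(L_U\times O_{U^c})+t$. Then some $\cp''\subseteq\cp'$ is $(t+7h)$-flat in $U$ and satisfies $\pi(\cp')\leq\nu_U(O)\pi(\cp'')$.

To see (3), choose by averaging a rectangle in $\cf_U(O)$ that covers $P_U\times O_{U^c}$ for all $P$ in a subcollection $\cp''$ of the required mass. Let $L''$ be the intersection of $\cp''$. For $P\in\cp''$, properties \ref{mono} and \ref{super} give
\begin{align*}
\ell(L'')-\ell(P_U\times L''_{U^c})&\leq\ell(L''_U\times L_{U^c})-\ell(P_U\times L_{U^c})+h\\
&\leq\ell(L''_U\times O_{U^c})-\ell(P_U\times O_{U^c})+t+3h\leq t+7h.
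\end{align*}

We now prove by induction on $|W|\geq1$ that if $\cp'$ is $O(h)$-flat in $W^c$, then
\begin{equation}\label{induction}
\pi(\cp')\lessapprox B_W\,(A_W/B_W)^{1/|W|}.
\end{equation}
The case $W=[d]$ is the proposition. Starting from this case, the flatness constants increase only a bounded number of times, which determines $b$.

By Proposition \ref{boxes} and (1), we may assume that there are $P^-,P^+\in\cp'$ such that $P_i$ lies between $P^-_i$ and $P^+_i$ for all $P\in\cp'$ and $i\in W$. Let $U:=\{i\in W:P_i^+\subseteq P_i^-\}$ and $V:=W\setminus U$. Then $L_U=P^+_U$ and $L_V=P^-_V$. By the flatness in $W^c$, observation (3) applies with $t=O(h)$ both to $(P^-,U)$ and to $(P^+,V)$.

Suppose first that $U$ and $V$ are non-empty. The first application of (3) produces a subcollection that is $O(h)$-flat in $V^c$, and the second produces one that is $O(h)$-flat in $U^c$. By the induction hypothesis,
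$$
\pi(\cp')\lessapprox B_UB_V(A_V/B_V)^{1/|V|}\quad\text{and}\quad\pi(\cp')\lessapprox B_UB_V(A_U/B_U)^{1/|U|}.
$$
Taking the geometric mean with the weights $|V|/|W|$ and $|U|/|W|$, and using \eqref{supermult}, we obtain \eqref{induction}.

Otherwise, by symmetry, we may assume that $U=W$. Observation (3) and hypothesis \ref{hC} give $\pi(\cp')\lessapprox B_W$. Moreover, $L_W=P_W^+$, so that $\ell(L)\leq\ell(P^+)+O(h)$. Thus \ref{hB} applies with $P=P^+$ and with every $P'\in\cp'$.

It follows that $\cp'$ is $O(H)$-flat in $W\setminus S$. By (2), it also follows that (3) applies to $(\tilde P^-,W\cap S)$ with $t=O(H)$. The resulting subcollection is $O(H)$-flat in $[d]$, so its mass is $\lessapprox1$ by \ref{hC}. Hence $\pi(\cp')\lessapprox\min\{A_W,B_W\}$, which implies \eqref{induction}.
\end{proof}

\begin{lemma}[Abundance of chains]\label{chains}
In Proposition \ref{geometry}, the set $X$ can be chosen so that, for every fixed $r$ and every $z\in K\setminus X$,
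$$
\nu(z)^r\lessapprox\sum_{P^1\supseteq\dots\supseteq P^r\ni z}\pi_{P^1}\cdots\pi_{P^r}.
$$
\end{lemma}

\begin{proof}
Let $\mu(P)\geq1$ be the $\pi$-mass of the rectangles $P'$ with $z\in P'\subseteq P$. By \eqref{volume}, we have $\vol_{[d]}(P)\leq\mu(P)$. Apply Proposition \ref{counting} with $S=[d]$ and $H=h$. Hypothesis \ref{hB} is trivial, and \ref{hC} holds by \ref{mono} after we remove the set of Lemma \ref{crude}(e). It follows that the rectangles with $\mu(P)\leq t$ have mass $\lessapprox t$, for all $t\leq q^C$. Therefore, for every $P$, half of the mass $\mu(P)$ is carried by rectangles $P'\subseteq P$ with $\mu(P)\lessapprox\mu(P')$. We iterate this $r$ times, starting from $K$.
\end{proof}

\subsection*{Fifth step: Dividing the characteristic between the two weights}
The volume of $\sigma$ in some directions and the volume of $w$ in the other directions cannot both be large:

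\begin{proposition}[Volumes in complementary directions]\label{coupling}
Given $M$, there is $h=C\log q$ with the following property. For each rectangle $K$ and each $S\subseteq[d]$, there is a power of two $A\in[1,Q]$ such that:
\begin{enumerate}[label=(\alph*)]
\item For $z\in K$ outside a set of $\sigma$-measure at most $q^{-M}\sigma(K)$, the levels of $\sigma$ satisfy \ref{mono} and \ref{super} in $K$, and
$$
\vol_{[d]}(P)\leq q^\varepsilon Q,\qquad\vol_S(P_S\times K_{S^c})\leq q^\varepsilon A\qquad(z\in P\subseteq K).
$$
\item The same holds with $(w,S^c,2Q/A)$ in place of $(\sigma,S,A)$.
\end{enumerate}
\end{proposition}

\begin{proof}
We use Proposition \ref{geometry} and Lemma \ref{chains} with the exponent $M+1$. All the events below are understood to exclude the exceptional sets.

For a weight of characteristic at most $Q$, normalized to a probability, the sum over chains in Lemma \ref{chains} has expectation $\lessapprox Q^r$, by Lemma \ref{crude}(c). For large $r$, the event $\nu>q^\varepsilon Q$ thus has probability at most $q^{-M-1}$. By \eqref{volume}, this gives the bounds for $\vol_{[d]}$. It also settles the cases $S=\emptyset$ and $S=[d]$, with $A=1$ and $A=Q$ respectively.

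In the remaining cases, $P$ denotes a subrectangle of $K_S$ and $P'$ a subrectangle of $K_{S^c}$. Let $\sigma_{P'}$ be the average of $\sigma$ over $P'$, and let $\bp_{P'}$ be the probability on $K_S$ proportional to it. Define $w_P$ and the probability $\bp'_P$ on $K_{S^c}$ in the same way. Put $\bp:=\bp_{K_{S^c}}$ and $\bp':=\bp'_{K_S}$. Let $\pi,\nu$ and $\pi',\nu'$ be given by Proposition \ref{geometry} for these two weights. We claim that, for $1\leq B\leq Q$,
\begin{equation}\label{product}
\bp(\nu>q^\varepsilon B)\,\bp'(\nu'>q^\varepsilon Q/B)\leq q^{-2M-2}.
\end{equation}

Since $\gamma_P(\sigma_{P'})\gamma_{P'}(w_P)\geq\gamma_{P\times P'}(\sigma w)\geq1$, every pair $(P,P')$ is of at least one of the types
$$
\text{I:}\ \ \av{\sigma}_{P\times P'}\leq B\gamma_P(\sigma_{P'}),\qquad\text{II:}\ \ \av{w}_{P\times P'}\leq(Q/B)\gamma_{P'}(w_P).
$$
Applying \eqref{pair} to $P\times P'$, $P\times K_{S^c}$, $K_S\times P'$ and $K$, we get
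$$
\frac{\bp_{P'}(P)}{\bp(P)}\cdot\frac{\bp'_P(P')}{\bp'(P')}\geq Q^{-2}.
$$
Call the pair {\it regular} if both ratios are at most $q^{M'}$. Then both are at least $q^{-M'-2}$.

At a point $(x,y)\in K_S\times K_{S^c}$, we count rectangles $P\ni x$ and $P'\ni y$ with the weights $\pi$ and $\pi'$. Let $N_0$ count the irregular pairs. Let $N_1$ count the tuples $(P^1\supseteq\dots\supseteq P^r;P')$ in which all the pairs $(P^j,P')$ are regular and of type I. Define $N_2$ symmetrically, with type II. By Lemma \ref{crude}(c), the expectations under $\bp\times\bp'$ satisfy
$$
\be N_0\lessapprox q^{2-M'},\qquad\be N_1\lessapprox q^{M'+3}B^r,\qquad\be N_2\lessapprox q^{M'+3}(Q/B)^r.
$$
For $N_0$, we bound $\bp(P)$ by $q^{-M'}\bp_{P'}(P)$, or $\bp'(P')$ by $q^{-M'}\bp'_P(P')$. For $N_1$, we bound $\bp(P^r)$ by $q^{M'+2}\bp_{P'}(P^r)$, and then sum over $P^r,\dots,P^1$ and $P'$ in turn.

Take a chain of length $2r$ through $x$ and one through $y$. The $2r\times2r$ array of their pairs contains an irregular pair, or $r$ pairs of type I with a common $P'$, or $r$ pairs of type II with a common $P$. Hence Lemma \ref{chains} gives
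$$
1\lessapprox\frac{N_0}{\nu\nu'}+\frac{N_1}{\nu^r\nu'}+\frac{N_2}{\nu(\nu')^r}.
$$
The left-hand side of \eqref{product} is therefore $\lessapprox q^{2-M'}+q^{M'+3-\varepsilon r}$. Choosing first $M'$ and then $r$ large proves the claim.

Let $A\geq1$ be the least power of two with $\bp(\nu>q^\varepsilon A)\leq q^{-M-1}$. By the first part of the proof, $A\leq Q$. We also have $\bp'(\nu'>2q^\varepsilon Q/A)\leq q^{-M-1}$: this follows from \eqref{product} with $B=A/2$ if $A>1$, and from the first part if $A=1$. We conclude by \eqref{volume}.
\end{proof}

\subsection*{Sixth step: Dividing the directions between the two weights}
We now prove Proposition \ref{model}. The exponent $M=M(d)$ and the number $h_1=C\log q\geq2\log q$ are specified in the course of the argument. They do not depend on the weights or on the functions.

Fix a rectangle $K$ and a direction $i$. Let $I$ run upwards through the ancestors of $K_i$, until $\log(\av{\sigma}_{I\times K_{i^c}}/\av{\sigma}_K)$ first leaves $(-2h_1,2h_1)$. We put $i\in S$ if it leaves downwards, and $i\notin S$ if it leaves upwards or not at all. If $i\notin S$, then the levels of $\sigma$ have this property:
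\begin{equation}\label{shield}
\parbox{0.82\textwidth}{If $I\supseteq K_i$ and $\ell(I\times K_{i^c})\leq\ell(K)-3h_1$, then there is $I'$ with $K_i\subseteq I'\subseteq I$ and $\ell(I'\times K_{i^c})>\ell(K)+h_1$.}
\end{equation}
If $i\in S$, then the levels of $w$ have this property, by \eqref{pair}.

Proposition \ref{coupling}, with the exponent $(d+1)M+3$, assigns a number $A$ to $K$ and $S$. There are $\lessapprox1$ possible pairs $(S,A)$. Let $\mathcal K$ be the collection of all $K$ with a given pair, and let $\ca:=\{R:R\prec K\text{ for some }K\in\mathcal K\}$. We claim that
\begin{equation}\label{energy}
\ce_\sigma(f;\ca)\lessapprox q^\varepsilon Q^{1-1/d}A^{1/d}\int|f|^2/\sigma.
\end{equation}
The same proof gives the corresponding estimate for $w$, with $2Q/A$ in place of $A$.

The rectangles $R\prec K$ have at most $(k+1)^d$ shapes. Hence, by the Cauchy--Schwarz inequality and \eqref{pair}, the contribution of $\mathcal K$ to \eqref{form} is
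$$
\lessapprox Q^{1/2}\ce_\sigma(f;\ca)^{1/2}\ce_w(g;\ca)^{1/2}\lessapprox q^\varepsilon Q^{\frac12+1-\frac1d+\frac1{2d}}\norm{f}_{L^2(1/\sigma)}\norm{g}_{L^2(1/w)}.
$$
The exponent of $Q$ equals $\alpha_d$. It remains to prove the claim.

\begin{proof}[Proof of \eqref{energy}]
By Lemma \ref{restricted}, we may assume that $|f|\leq\sigma1_F$ and replace the integral by $\sigma(F)$. If $R\prec K$, then $|\ell(R)-\ell(K)|\leq\log q$ and $\sigma(R)\geq q^{-2}\sigma(K)$. By \eqref{tail}, we may therefore discard the $K$ with $\sigma(F\cap K)\leq q^{-C_d}\sigma(K)$. By Lemma \ref{crude}(a), the union $\Omega$ of the remaining $K$ satisfies $\sigma(\Omega)\leq q^{C_d}\sigma(F)$. We fix $M=M(d)$ so large that the error terms $q^{C_d-M}\sigma(\Omega)$ below are at most $\sigma(F)$. This also fixes $h$ in Proposition \ref{coupling}.

{\it The exceptional sets.} Let $\tilde\Omega\supseteq\Omega$ be the union of the rectangles in which $\Omega$ has density at least $\delta:=q^{-M'}$. Let $X_K$ be the union of the exceptional set of Proposition \ref{coupling}(a) and of all rectangles $L\subseteq K$ such that
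$$
\ell(L)\leq\ell(K)+bh+C_d\log q,\qquad I\times L_{i^c}\subseteq\Omega,\qquad I\times K_{i^c}\not\subseteq\tilde\Omega
$$
for some $i$ and some $I\supseteq K_i$. For each $i$, it is enough to consider the smallest $I$ that satisfies the last condition. Hence these $L$ cover a fraction at most $d\delta$ of $K$. By Lemma \ref{crude}(b), we can fix $M'$ so that $\sigma(X_K)\leq q^{-(d+1)M-2}\sigma(K)$.

We have $\sigma(\tilde\Omega)\leq q^C\sigma(F)$. By Lemma \ref{crude}(d), we can now fix $h_1$ and a set $X$ such that
\begin{equation}\label{globalmono}
\ell(P)\geq\ell(R)-h_1\quad\text{if }P\subseteq R\subseteq\tilde\Omega\text{ and }P\not\subseteq X,
\end{equation}
with $\sigma(X)$ so small that $\ce_\sigma(f1_X;\ca)\leq\sigma(F)$ by \eqref{tail}.

Let $\pi$ be given by Proposition \ref{domination} for $\sigma$, $\Omega$ and $M$. Let $H$ be a sufficiently large fixed multiple of $h+h_1$. We add to $X$ an equally small set from Lemma \ref{crude}(e), with $t=bH$. We may now assume that $f$ vanishes on $X$.

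{\it Reduction to counting.} For $R\in\ca$, choose $K\succ R$ in $\mathcal K$ and put $X_R:=X_K$. Proposition \ref{domination} produces a collection $\cg$. Each $P\in\cg$ lies in some $K(P)\in\mathcal K$ with
$$
|\ell(P)-\ell(K(P))|\leq C_d\log q,\qquad\sigma(P\cap X_{K(P)})\leq q^{-M}\sigma(P).
$$
Let $\cp(z):=\{P\in\cg:z\in P\setminus X_{K(P)}\}$. Using also Lemma \ref{crude}(c), we obtain
$$
\ce_\sigma(f;\ca)\lessapprox\int_{F\setminus X}\pi(\cp(z))\,\sigma(z)\,\mathrm dz+\sigma(F).
$$
It suffices to check the hypotheses of Proposition \ref{counting} for $\cp(z)$ when $z\notin X$. Hypothesis \ref{hA} holds with the bounds $q^\varepsilon Q$ and $q^\varepsilon A$, by Proposition \ref{coupling}. Hypothesis \ref{hC} holds by \ref{mono} and the choice of $X$.

For \ref{hB}, let $P,P',L$ be as there, and let $K:=K(P)$. Take $i\notin S$ and $I:=K(P')_i$. Then $I\times L_{i^c}\subseteq K(P')\subseteq\Omega$. We show that
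\begin{equation}\label{nopast}
\ell(I\times L_{i^c})\geq\ell(K)-4h_1.
\end{equation}
If $I\subseteq K_i$, this follows from \eqref{globalmono}. Otherwise $I\supseteq K_i$, and $I\times K_{i^c}\subseteq\tilde\Omega$ because $z\notin X_K$. Then \eqref{globalmono} rules out the conclusion of \eqref{shield}, so that $\ell(I\times K_{i^c})>\ell(K)-3h_1$. Another application of \eqref{globalmono} gives \eqref{nopast}.

Thus enlarging one side $L_i$, with $i\notin S$, to $K(P')_i$ lowers the level by $O(h+h_1)$. By \ref{super} in $K(P')$, the same is true when all these sides are enlarged together. This is \ref{hB}, and the proof of Theorem \ref{main}(a) is complete.
\end{proof}

\subsection*{Seventh step: Optimality of the exponent}
A hyperbolic region also underlies Lerner's example \cite{lerner}. We pack disjoint copies of such a region, as in H. Bohr's classical construction, and we use random signs, as in \cite{hu}. The result is then iterated at widely separated frequencies, in the manner of J. Bourgain \cite{bourgain}.

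From now on, rectangles are arbitrary axis-parallel boxes in $\br^d$, and implicit constants depend only on $d$. Let $n$ be a large integer, let $Q:=n^d$, and let $\rho(x):=e^{-n}\prod_i(1+|x_i|)$. Define the {\it star} $\Sigma:=\{\rho\leq1\}$, its {\it core} $\{\max_i|x_i|\leq e^{n/(2d)}\}$, and its {\it shell} $\{1/2<\rho<1,\ \min_i|x_i|>2e^{n/(2d)}\}$. In the variables $t_i:=\log(1+|x_i|)$, we have $\rho^{-1}\mathrm dx=e^n\mathrm dt$ on each orthant. Hence the star and the shell have measure comparable to $n^{d-1}e^n$, and the integral of $1/\rho$ over the core is comparable to $Qe^n$.

By Vitali's covering theorem, finitely many disjoint homothetic copies of the star fill half of $(0,1/4)^d$. We transfer $\rho$ to each copy. Let $W:=Q-1+1/\rho$ on the copies and $W:=Q$ elsewhere, and extend everything $\bz^d$-periodically. The weight $W$ is continuous.

\begin{lemma}[Averages of the basic weight]\label{basicweight}
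If a rectangle $P$ lies in the part $\{\rho\leq1/2\}$ of one of the stars, then $\av{W}_P\av{W^{-1}}_P\lesssim Q$. Otherwise $\av{W}_P\lesssim Q$.
\end{lemma}

\begin{proof}
In the first case, $\av{W}_P\av{W^{-1}}_P\leq1+\av{\rho^{-1}}_P\av{\rho}_P\lesssim n^d$, since each variable contributes a factor $O(n)$.

In the second case, since the stars are disjoint, it suffices to show that $\int_{P\cap\Sigma}\rho^{-1}\lesssim n^d|P\cap\Sigma|$ whenever $P\not\subseteq\{\rho\leq1/2\}$. By symmetry, we may assume that $P$ lies in an orthant and equals $\prod_i[u_i,u_i+a_i]$ in the variables $t$. We may also truncate $P$ so that $a_i\leq n$. If $\sum_iu_i\geq n-2$, then $\rho\gtrsim1$ on $P$, and we are done.

Otherwise $\sum_i(u_i+\theta a_i)=n-\log2$ for some $\theta\in[1/(dn),1]$. The box $\prod_i[u_i,u_i+\theta a_i]$ lies in $P\cap\Sigma$, and therefore
\[
|P\cap\Sigma|\geq\tfrac12e^n\prod_i(1-e^{-\theta a_i})\gtrsim n^{-d}e^n\prod_ia_i\geq n^{-d}\int_{P\cap\Sigma}\rho^{-1}.\qedhere
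\]
\end{proof}

Let $T$ be the $d$-fold Hilbert transform on the torus $\br^d/\bz^d$. A {\it line average} is an average over a full period in one variable.

\begin{lemma}[The basic function]\label{basicfunction}
There is a periodic dyadic step function $s$ with values in $\{0,2\}$ and with all line averages equal to $1$, which vanishes on the part $\{\rho\leq1/2\}$ of every star and satisfies
$$
\inf_{c\in\br}\int_{\{s=0\}}|Ts-c|^2W\gtrsim Q^2/n.
$$
\end{lemma}

\begin{proof}
Let $E$ be a finite union of dyadic cubes in the shells. Set $s:=2\cdot1_E$ on $[0,1/2)^d$, and extend it so that $s-1$ changes sign under translation by $1/2$ in any variable. Then all the line averages equal $1$.

Let $g_j$ equal $1/\rho$ on the $j$th core and $0$ elsewhere, and let $g:=\sum_j\pm g_j$. Then $\int g^2/W\leq\norm{g}_1\lesssim n$, and
$$
|\av{Ts,g}|=\Big|\int_{[0,1/2)^d}(2\cdot1_E-1)\,\tilde Tg\Big|,
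$$
where $\tilde T$ has the kernel $\prod_i2/\sin(2\pi(x_i-y_i))$. For $x$ in the $j$th shell, this kernel has constant sign on the $j$th core, and so $|\tilde Tg_j(x)|\gtrsim Q$. Averaging over the signs, we find a choice for which the integral of $|\tilde Tg|$ over the shells is $\gtrsim Q$. Then $|\int_E\tilde Tg|\gtrsim Q$ for some $E$. Either this $E$ or the empty set gives $|\av{Ts,g}|\gtrsim Q$.

If $|c|\leq c_0Q/n$, with $c_0$ small, then $|\av{Ts-c,g}|\gtrsim Q$, and the estimate follows from the Cauchy--Schwarz inequality. Otherwise $|c|$ is large, since $d\geq2$. As $\norm{Ts}_2\leq1$ and $W\geq Q$, the integral is then $\gtrsim Qc^2\gtrsim Q^2/n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(b)]
Starting from $w_0=f_0=1$, we construct for $j\leq Q$ continuous positive periodic weights $w_j$ and bounded periodic functions $f_j$ such that:
\begin{enumerate}
\item The line averages of $f_j$ equal $1$, those of $w_j$ are at most $C_1Q$, and those of $1/w_j$ are at most $1+2j/Q$.
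\item $[w_j]_{A_2}\leq C_2Q+j$.
\item $\int f_j^2w_j\leq1+j/Q$ and $V_j:=\inf_c\int|Tf_j-c|^2w_j\geq c_1jQ^2/n$.
\end{enumerate}
Choose a continuous periodic $\chi$ with $0\leq\chi\leq s/2$ that is sufficiently close to $s/2$ in $L^1$, and then a sufficiently large power of two $N$. Set
$$
w_{j+1}(x):=W(x)^{1-\chi(x)}\big(\tfrac12w_j(Nx)\big)^{\chi(x)},\qquad f_{j+1}(x):=s(x)f_j(Nx).
$$

The functions $W$ and $\chi$ are uniformly continuous, and $[w_j^\theta]_{A_2}\leq[w_j]_{A_2}$ for $0\leq\theta\leq1$. Hence there is $\beta>0$, independent of $N$, such that $\av{w_{j+1}}_P\av{w_{j+1}^{-1}}_P\leq[w_j]_{A_2}+1$ whenever all the sides of $P$ are at most $\beta$.

If some side of $P$ exceeds $\beta$, we use the arithmetic--geometric mean inequality and average along that side first. Uniformly in such $P$, as $N\to\infty$,
\begin{align*}
\av{w_{j+1}}_P&\leq\av{W}_P+\tfrac12C_1Q\av{\chi}_P+o(1),\\
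\av{w_{j+1}^{-1}}_P&\leq\av{W^{-1}}_P+2(1+2j/Q)\av{\chi}_P+o(1).
\end{align*}
Since $W\geq Q$, and $\chi=0$ where $\rho\leq1/2$, Lemma \ref{basicweight} gives (2). The same estimates give the bounds in (1), because the line averages of $\chi$ are at most $1/2$ and those of $W$ are $O(Q)$. The line averages of $f_{j+1}$ equal $1$ once $s$ is constant on the dyadic cubes of side $1/N$.

Every frequency of $f_j-1$ has all its coordinates non-zero. Approximating by trigonometric polynomials, we see that $Tf_{j+1}-Ts-s\cdot(Tf_j)(N\cdot)$ tends to $0$ in $L^2$. Let first $N\to\infty$ and then $\chi\to s/2$. Then $\int f_{j+1}^2w_{j+1}$ tends to $\int f_j^2w_j$. The quadratic polynomial $c\mapsto\int|Tf_{j+1}-c|^2w_{j+1}$ tends to
$$
\int_{\{s=0\}}|Ts-c|^2W+\int_{\{s=2\}}\int|Ts(x)+2Tf_j(y)-c|^2\,\frac{w_j(y)}2\,\mathrm dy\,\mathrm dx.
$$
The second term is at least $V_j$, so (3) follows from Lemma \ref{basicfunction}.

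Finally, on $\br^d$, take $w:=w_Q(N\cdot)$ and $f:=1_{[0,1]^d}f_Q(N\cdot)$. Then $[w]_{A_2}\lesssim Q$ and $\int f^2w\leq2$. The same separation of frequencies shows that, for large $N$,
$$
\int_{[0,1]^d}|H_1\cdots H_df|^2w\geq\tfrac12V_Q\gtrsim Q^3/n=Q^{2\alpha_d}.
$$
Thus the norm is $\gtrsim Q^{\alpha_d}\gtrsim[w]_{A_2}^{\alpha_d}$. It tends to infinity with $n$, and so does $[w]_{A_2}$, by part (a).
\end{proof}

\end{document}
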